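\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{center}
\textbf{Limiting Spectra of Polynomials in Wigner Matrices with Two Moments}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The spectrum of a self-adjoint polynomial in independent Wigner matrices converges to that of the same polynomial in free semicircular variables when the entries have four moments, and this fails for heavier tails. This paper finds the limit below four moments, for every polynomial with matrix coefficients in Wigner and i.i.d.\ matrices. Let \(\Sigma_k\) be the closure of the union of the spectra obtained by perturbing the free variables by a weighted tree with at most \(k\) edges. If the entries are centered with variance one, and nothing else is assumed, then there are asymptotically no eigenvalues outside \(\Sigma_\infty.\) If their law is regularly varying with index \(\alpha,\) then the spectrum converges to \(\Sigma_k\) for
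\[2+\frac{2}{k+1}<\alpha<2+\frac{2}{k},\]
and to \(\Sigma_\infty\) for \(\alpha=2.\) At each critical tail \(x^{-2-2/k},\) the new eigenvalues converge to a Poisson cluster process; the deformed Fr\'echet law of Diaconu is the case of one matrix and \(k=1.\) All these transitions occur for a single polynomial: the limit of the smallest eigenvalue of \((X_1-4)^2+(X_2-4)^2\) jumps at every \(\alpha=2+2/k.\)
\end{abstract}

\section{Introduction}

The effect of the tail of the entries on the largest eigenvalue of one Wigner matrix is well understood. With a finite fourth moment, this eigenvalue tends to \(2\) (Bai and Yin~\cite{BY}). With tail index \(\alpha<4,\) it diverges and has Fr\'echet fluctuations (Soshnikov~\cite{So}, Auffinger et al.~\cite{ABP}). Diaconu~\cite{Di} settled the boundary case \(x^4\PP(|a|>x)\to c,\) a crossover anticipated by Biroli et al.~\cite{BBP}: the limit is \(f(\zeta),\) where \(\zeta\) is Fr\'echet, \(f(x)=x+1/x\) for \(x\geq1,\) and \(f(x)=2\) for \(x<1.\) Han~\cite{Ha} extended this law to sparse, band, and sample covariance matrices.

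Many models are polynomials in several independent matrices, and their spectra have inner edges and gaps as well. The theory of strong convergence shows that, for light tails, free probability predicts the entire spectrum. This is due to Haagerup and Thorbj{\o}rnsen~\cite{HT} and Schultz~\cite{Sc} for Gaussian entries, and to Anderson~\cite{An} under a finite fourth moment. Below four moments, the known results on edges and gaps concern specific models, and they show different behaviors. The lower edge of a sample covariance matrix needs only a finite variance (Tikhomirov~\cite{Ti}), whereas the extreme eigenvalues of sample correlation matrices have transitions at intermediate tail indices (Li et al.~\cite{LLLXZ}). This paper determines the limiting spectrum of an arbitrary self-adjoint polynomial in this range.

Throughout, \(a\) is a real random variable with \(\E[a]=0\) and \(\E[a^2]=1,\) and \(X=(X_1,\dots,X_d)\) are independent \(n\times n\) matrices with entries distributed as \(a/\sqrt n.\) Each index \(c\) has a fixed type: either \(X_c\) is \emph{Wigner} (symmetric, with independent entries on and above the diagonal) or it is \emph{i.i.d.}\ (all entries independent). Let \(s=(s_1,\dots,s_d)\) be \(*\)-free, with \(s_c\) standard semicircular in the first case and standard circular in the second. They generate a von Neumann algebra with a faithful trace \(\tau,\) and act on \(L^2(\tau).\) Denote by \(\Omega\in L^2(\tau)\) the unit, and by \(\omega\) the rank one projection on \(\Omega.\) Fix a non-zero self-adjoint polynomial \(P\) in \(d\) noncommuting variables and their adjoints, with coefficients in \(\C^{p\times p}.\)

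An \emph{array} of size \(r\) is a tuple \(F=(F_1,\dots,F_d)\) of real \(r\times r\) matrices, with \(F_c\) symmetric for Wigner \(c.\) Put \(\|F\|=\max_c\|F_c\|\) and
\[s^F_c=s_c\otimes\one_r+\omega\otimes F_c\qquad\text{on }L^2(\tau)\otimes\C^r.\]
A \emph{weighted tree} \(T\) is a finite tree in which every edge has a color \(c\leq d,\) a weight \(w>0,\) and, if \(c\) is of i.i.d.\ type, an orientation. Identify \(T\) with the array whose \(c^{th}\) matrix is the weighted adjacency matrix of the edges of color \(c.\) With \(|T|\) the number of edges, define
\[\Sigma_k=\overline{\bigcup_{|T|\leq k}\spec P(s^T)}\quad(0\leq k\leq\infty),\qquad\alpha_k=2+\frac2k,\qquad\alpha_0=\infty.\]
Thus \(\Sigma_0=\spec P(s).\) Since \(P(s^F)\) is a finite rank perturbation of \(P(s)\otimes\one_r,\) its spectrum outside \(\Sigma_0\) consists of isolated eigenvalues of finite multiplicity. Say \(a\) \emph{has index} \(\alpha\) if \(\PP(|a|>x)\) is regularly varying with exponent \(-\alpha.\) An event holds \emph{with high probability} if its probability tends to one as \(n\to\infty.\) The main result is:

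\begin{theorem}\label{main}
Let \(k\geq0\) be an integer.

\((a)\) Any fixed compact set disjoint from \(\Sigma_\infty\) contains no eigenvalue of \(P(X)\) with high probability. If \(x^{\alpha_{k+1}}\PP(|a|>x)\to0,\) then \(\Sigma_\infty\) can be replaced by \(\Sigma_k.\)

\((b)\) Any fixed open set meeting \(\Sigma_0\) contains an eigenvalue of \(P(X)\) with high probability. If \(a\) has index \(\alpha\in[2,\alpha_k),\) then \(\Sigma_0\) can be replaced by \(\Sigma_k.\)

In particular, in the sense of \((a)\) and \((b),\) \(\spec P(X)\) converges to \(\Sigma_k\) if \(a\) has index \(\alpha\in(\alpha_{k+1},\alpha_k),\) and to \(\Sigma_\infty\) if it has index \(2.\)
\end{theorem}

The second result counts the eigenvalues that appear at each step. For \(k\geq1,\) let \(\Xi_n\) and \(\Xi^T\) be the counting measures of the eigenvalues of \(P(X)\) and \(P(s^T)\) in \(\R\setminus\Sigma_{k-1}.\) Let \(\nu_k\) be the measure on weighted trees with vertices \(0,\dots,k\) that gives each colored, oriented tree the measure \(\frac1{(k+1)!}\prod_e\alpha w_e^{-\alpha-1}dw_e\) on its weights.

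\begin{theorem}\label{poisson}
Suppose \(a\) has index \(\alpha>2,\) and let \(\Lambda_n=n^{k+1}\PP(|a|>\sqrt n)^k.\) The following hold in the vague topology on \(\R\setminus\Sigma_{k-1}.\)

\((a)\) If \(\Lambda_n\to\Lambda\in(0,\infty),\) then \(\Xi_n\Rightarrow\sum_{T\in\mathcal T}\Xi^T,\) where \(\mathcal T\) is a Poisson process with intensity \(\Lambda\nu_k.\) This applies with \(\Lambda=c^k\) when \(x^{\alpha_k}\PP(|a|>x)\to c\in(0,\infty).\)

\((b)\) If \(\Lambda_n\to\infty,\) then \(\Xi_n/\Lambda_n\to\int\Xi^T\,d\nu_k(T)\) in probability.
\end{theorem}

The third shows that none of the critical indices is superfluous.

\begin{theorem}\label{example}
Let \(X_1,X_2\) be Wigner, and \(P_\lambda=(x_1-\lambda)^2+(x_2-\lambda)^2.\)

\((a)\) If \(|\lambda|\leq\sqrt2,\) then \(\lambda_{\min}(P_\lambda(X))\to\min\spec P_\lambda(s)\) in probability, whatever the law of \(a.\)

\((b)\) There are numbers \(z_0>z_1>z_2>\cdots,\) with \(z_1=6+4\sqrt3\) and limit \(z_\infty=4\sqrt{14}-14,\) such that \(\lambda_{\min}(P_4(X))\to z_k\) in probability if \(a\) has index \(\alpha\in(\alpha_{k+1},\alpha_k).\) For index \(2,\) the limit is \(z_\infty.\)
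\end{theorem}

Although \(\|X_c\|\to\infty\) for \(\alpha<4,\) strong convergence persists for the resolvents, with a norm that depends on \(k.\)

\begin{corollary}\label{resolvents}
Let all the matrices be Wigner, and \(R(x)=((i-x_c)^{-1})_{c\leq d}.\) Suppose \(a\) has index \(\alpha\in(\alpha_{k+1},\alpha_k),\) or index \(2,\) in which case put \(k=\infty.\) Then for every \(*\)-polynomial \(Q,\)
\[\|Q(R(X))\|\to\sup_{|T|\leq k}\|Q(R(s^T))\|\quad\text{in probability}.\]
\end{corollary}

Three comments place these results. First, the case \(k=0\) of Theorem~\ref{main} is the conclusion of \cite{An}, in probability. For \(P=x_1\) and a single edge of weight \(w>1,\) \(\Xi^T=\delta_{f(w)}+\delta_{-f(w)},\) and Theorem~\ref{poisson}\((a)\) gives the law of \cite{Di}. It also gives the limiting law of the norm of any polynomial at the tail \(x^{-4}\) (subsection~\ref{outliers}). The first claim of Theorem~\ref{main}\((a)\) extends the phenomenon of \cite{Ti} to all polynomials, and by \((b)\) the set \(\Sigma_\infty\) in it cannot be reduced. Taking \(P=Q^*Q\) covers the smallest singular value of any polynomial \(Q.\)

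Second, \(\alpha_k\) is the threshold of Erd\H{o}s and R\'enyi~\cite{ER} at which trees with \(k\) edges appear in the graph of the entries of order \(\sqrt n.\) The closest precedent is \cite{LLLXZ}, which finds a staircase at the same indices, with Poisson limits, for sample correlation matrices. There the outliers come from stars, and self-normalization keeps the entries bounded. Those matrices are not polynomials, and neither result contains the other.

Third, outliers created by a fixed number of bounded spikes are described by a determinant equation (Belinschi et al.~\cite{BBC}). Here the spikes are numerous and unbounded, and a polynomial multiplies them together, so small errors in that equation could be greatly amplified. The proof avoids this by counting eigenvalues through inertia. In a \emph{minimal} linearization, the relevant Green function is strictly monotone in the spectral parameter. Every small error can then be traded for a small change of that parameter, regardless of the number and size of the spikes. Under two moments alone, the large entries also form cycles, and a separate expansion shows these create no eigenvalues outside \(\Sigma_\infty.\)

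The results concern bounded spectral windows and convergence in probability. The growth rate of \(\|P(X)\|\) for \(\alpha<4,\) and entries of infinite variance, are not treated.

Subsections~\ref{decomp} and \ref{comparison} split \(X\) and state the comparison on which all the proofs rest. Section~\ref{tools} proves this comparison and deals with the cycles. Section~\ref{limits} deduces the results above.

\subsection{A Matrix Decomposition}\label{decomp}

Two known theorems control the small entries. Write \(d_H\) for the Hausdorff distance.

\begin{theorem}[{Brailovskaya and van Handel~\cite[Theorem 2.6]{BH}}]\label{bvh}
Let \(Z=Z_0+\sum_iZ_i\) be Hermitian of dimension \(D,\) with \(Z_0\) deterministic and the \(Z_i\) independent, Hermitian, centered, and of norm at most \(R.\) Let \(Z'\) be Gaussian with the same mean and covariance, coupled to \(Z\) in any way. Put \(\sigma^2=\|\E[(Z-Z_0)^2]\|\) and \(\sigma_*^2=\sup_{\|u\|=\|v\|=1}\E|\langle u,(Z-Z_0)v\rangle|^2.\) Then for a universal \(C\) and all \(t\geq0,\)
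\[\PP\big(d_H(\spec Z,\spec Z')>C(\sigma_*t^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt)\big)\leq De^{-t}.\]
\end{theorem}

\begin{theorem}[{Schultz~\cite{Sc}; see also \cite{BBH}}]\label{schultz}
Let \(G_1,\dots,G_d\) be independent, with \(G_c\) a GOE or a real Ginibre matrix according to the type of \(c,\) and off-diagonal variance \(1/n.\) For every \(*\)-polynomial \(Q\) with matrix coefficients, the norm and the normalized trace of \(Q(G)\) converge in probability to those of \(Q(s).\) Consequently, \(d_H(\spec Q(G),\spec Q(s))\to0\) in probability for self-adjoint \(Q.\)
\end{theorem}

The Ginibre case is included in \cite{Sc}, since the symmetric and antisymmetric parts of such a matrix belong to the two real ensembles treated there.

The decomposition uses the resampling of Aggarwal~\cite{Ag} and Han~\cite{Ha}; the latter also combined it with the results of \cite{BH}. Fix \(\gamma\in(0,1/2).\) For each independent entry \(a/\sqrt n\) of \(X,\) let \(\chi\) be the indicator of \(|a|>n^\gamma,\) and let \(a'\) be an independent variable with the law of \(a\) conditioned on \(|a|\leq n^\gamma.\) Centering the three terms in
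\[a=\big(a(1-\chi)+a'\chi\big)+a\chi-a'\chi\]
and dividing by \(\sqrt n\) gives arrays with
\[X=W+F-V.\]
The law of the first term given \(a\chi\) is always that of \(a',\) so \(W\) and \(F\) are independent. The entries of \(W\) and \(V\) are bounded by \(2n^{\gamma-1/2},\) with variances \((1+o(1))/n\) and \(o(1/n),\) respectively. Theorem~\ref{bvh}, applied to Hermitian dilations, gives \(\|V\|\to0\) in probability. The entries of \(F\) satisfy
\begin{equation}\label{variance}
\E[(F_c)_{uv}]=0,\qquad\E[(F_c)_{uv}^2]\leq\eta_n/n,\qquad\eta_n:=\E[a^2\chi]+1/n\to0.
\end{equation}
In particular, if \(F^\circ\) is \(F\) with its diagonals removed, then \(\|F-F^\circ\|\to0\) in probability.

Let \(F^\sharp_c\) be the part of the singular value decomposition of \(F_c\) with singular values above \(\eta_n^{1/4},\) and let \(\Pi\) be the projection on the sum of the ranges of the \(F_c^\sharp\) and their transposes. By (\ref{variance}), the expected rank of \(\Pi\) is at most \(2dn\eta_n^{1/2}.\) Hence there is a deterministic \(r_n=o(n)\) such that with high probability
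\begin{equation}\label{split}
X=Y+F^\sharp,\qquad\|Y-W\|=o(1),\qquad\|F^\sharp-F\|=o(1),\qquad\operatorname{rank}\Pi\leq r_n.
\end{equation}

\subsection{A Comparison}\label{comparison}

Let \(\N(M,I)\) be the number of eigenvalues of \(M\) in \(I,\) with multiplicity. Call a connected component of \(\R\setminus\Sigma_0\) a \emph{gap}. The next theorem says that inside the gaps the small entries can be replaced by their free limit, however large \(F\) is.

\begin{theorem}\label{compare}
Let \(I\) be a compact interval, and \(I'\supset I\) an open interval whose closure is compact and lies in a gap. There is \(\delta=\delta(P,I,I')>0\) such that with high probability, every array \(F'\) with \(\|F'-F\|\leq\delta\) satisfies
\[\N(P(X),I)\leq\N(P(s^{F'}),I'),\qquad\N(P(s^{F'}),I)\leq\N(P(X),I').\]
\end{theorem}

\section{Conditional Eigenvalue Counts}\label{tools}

This section is organized as follows:
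\begin{itemize}
\item \ref{linear} constructs a linearization whose Green function is strictly monotone;
\item \ref{small} describes the small entries on the range of \(\Pi;\)
\item \ref{counting} proves Theorem~\ref{compare};
\item \ref{cycles} shows that the cycles in \(F\) create no eigenvalues outside \(\Sigma_\infty.\)
\end{itemize}

\subsection{A Minimal Linearization}\label{linear}

Give each i.i.d.\ index \(c\) a second letter \(c^*,\) with \(x_{c^*}=x_c^*,\) and put \(c^*=c\) for Wigner indices. In this subsection, sums over \(c\) run over all the letters. The following is the classical Hankel construction of a minimal realization; see \cite{HMV} for the symmetric version and \cite{EKN} for its use in local laws.

\begin{lemma}\label{minimal}
There are an invertible Hermitian \(J\in\C^{N\times N},\) matrices \(A_c\) with \(A_{c^*}=A_c^*,\) and \(\Phi\in\C^{N\times p}\) with the following properties. Put
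\[A(x)=\sum_cA_c\otimes x_c,\qquad K(x)=J\otimes\one-A(x).\]
Then \(K(x)^{-1}\) is a polynomial, \(P(x)=\Phi^*K(x)^{-1}\Phi,\) and the ranges of the coefficients of \(\psi(x)=K(x)^{-1}\Phi\) span \(\C^N.\)
\end{lemma}

\begin{proof}
Write \(P=\sum_wP_w\otimes x_w\) as a sum over words, so that \(P_{w^*}=P_w^*.\) On the span of the elements \(w\otimes u,\) \(u\in\C^p,\) consider the Hermitian form
\[[w\otimes u,w'\otimes u']=u^*P_{w^*w'}u'.\]
Its radical contains \(w\otimes u\) whenever \(w\) is longer than \(\deg P.\) The quotient by the radical is therefore finite-dimensional. Identify it with \(\C^N,\) and the form with an invertible Hermitian \(J.\)

The maps \(S_c:w\otimes u\mapsto cw\otimes u\) satisfy \([S_cf,g]=[f,S_{c^*}g].\) Hence they descend to the quotient, where any product of more than \(\deg P\) of them vanishes. Let \(\iota u\) be the class of \(\emptyset\otimes u,\) and take \(A_c=JS_c\) and \(\Phi=J\iota.\) Then \(K(x)^{-1}=\sum_wS_wJ^{-1}\otimes x_w\) and \(\psi(x)=\sum_wS_w\iota\otimes x_w.\) Here \(S_w\iota u\) is the class of \(w\otimes u,\) and \(\iota^*JS_w\iota=P_w.\)
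\end{proof}

For real \(z,\) let
\[L(z,x)=\begin{pmatrix}z&\Phi^*\\ \Phi&K(x)\end{pmatrix}.\]
The Schur complement of \(K(x)\) is \(z-P(x).\) Thus \(L(z,x)\) and \(z-P(x)\) have kernels of the same dimension, and for \(|z|\) and \(\|x\|\) bounded,
\begin{equation}\label{inverse}
\|(z-P(x))^{-1}\|\leq\|L(z,x)^{-1}\|\leq C\big(1+\|(z-P(x))^{-1}\|\big).
\end{equation}
The lower right block of \(L(z,x)^{-1}\) is
\[\mathcal G(z,x)=K(x)^{-1}+\psi(x)(z-P(x))^{-1}\psi(x)^*.\]
For \(z\notin\Sigma_0,\) define the \(N\times N\) Hermitian matrix \(m(z)=(\mathrm{id}\otimes\tau)\mathcal G(z,s).\) The key property is
\begin{equation}\label{monotone}
m'(z)=-(\mathrm{id}\otimes\tau)\big[\psi(s)(z-P(s))^{-2}\psi(s)^*\big]\quad\text{is negative definite.}
\end{equation}
Indeed, for \(u\neq0,\) Lemma~\ref{minimal} shows \(u^*\psi(x)\) is a non-zero polynomial. Distinct words in \(s\) are linearly independent, as their action on the Fock space shows, so \(u^*\psi(s)\neq0.\) Since \(\tau\) is faithful and \((z-P(s))^{-2}\) is bounded below, (\ref{monotone}) follows.

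Call \(z\notin\Sigma_0\) \emph{regular} if \(m(z)\) is invertible. By (\ref{monotone}), all but at most \(N\) points of each gap are regular, and \(m^{-1}\) has a positive definite derivative at these points.

\subsection{The Small Entries}\label{small}

\begin{lemma}\label{bulk}
For every self-adjoint polynomial \(Q,\) in probability \(d_H(\spec Q(Y),\spec Q(s))\to0,\) the normalized trace of \(Q(Y)\) converges to that of \(Q(s),\) and
\begin{equation}\label{compress}
\big\|(\one\otimes\Pi)\big(Q(Y)-(\mathrm{id}\otimes\tau)Q(s)\otimes\one\big)(\one\otimes\Pi)\big\|\to0.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{split}), it suffices to show \(\|W\|\) is bounded with high probability and to treat \(W\) instead of \(Y.\) Condition on \(F,\) so that \(\Pi\) is a deterministic projection of rank at most \(r_n.\) The estimates below are uniform in \(\Pi.\)

The claims hold for the Gaussian tuple \(G\) of Theorem~\ref{schultz}. Only (\ref{compress}) needs an argument. The law of \(G\) is unchanged by simultaneous conjugation with an independent Haar matrix \(O\in SO(n).\) Let \(M\) be one of the \(n\times n\) blocks of \(Q(G),\) and \(u,v\) real unit vectors. Given \(M,\) the function \(O\mapsto\langle Ou,MOv\rangle\) is \(2\|M\|\)-Lipschitz with mean \(\langle u,v\rangle\Tr M/n.\) By concentration on \(SO(n),\) it deviates from its mean by \(\epsilon\) with probability at most \(Ce^{-cn\epsilon^2/\|M\|^2}.\) A union bound over nets of size \(9^{r_n}=e^{o(n)}\) in the range of \(\Pi\) gives (\ref{compress}).

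It remains to show that for every self-adjoint polynomial \(\tilde Q\) in one more variable,
\begin{equation}\label{transfer}
d_H(\spec\tilde Q(W,\Pi),\spec\tilde Q(G,\Pi))\to0\quad\text{in probability}.
\end{equation}
In degree one, apply Theorem~\ref{bvh} with \(t=3\log n,\) \(\sigma=O(1),\) \(\sigma_*=O(n^{-1/2}),\) and \(R=O(n^{\gamma-1/2}).\) The Gaussian counterpart of \(W\) can be coupled to be within \(o(1)\) of \(G\) in norm, so (\ref{transfer}) follows. In particular, \(\|W\|\leq3\) with high probability.

In general, apply the degree one case to the linearization \(L(z,\cdot)\) of \(\tilde Q.\) By (\ref{inverse}), for each \(\epsilon>0\) there is \(\epsilon'\in(0,\epsilon)\) such that for any fixed \(z\) in a given bounded interval, the following holds with high probability: if \(z\) is at distance at least \(\epsilon\) from one of the two spectra, then it is at distance at least \(\epsilon'\) from the other. Taking \(z\) in a grid of mesh less than \(\epsilon'\) bounds the left-hand side of (\ref{transfer}) by \(2\epsilon.\)

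This yields the first and third claims for \(W.\) For the trace, take \(\Pi\) to be the projection on a coordinate vector. Each diagonal entry of a block of \(Q(W)\) then converges in probability to the required limit. These entries are exchangeable and, with high probability, uniformly bounded, so their average converges too.
\end{proof}

For \(z\notin\Sigma_0,\) the function \(y\mapsto(z-y)^{-1}\) is a uniform limit of polynomials on a neighborhood of \(\Sigma_0.\) Lemma~\ref{bulk} therefore gives, in probability,
\begin{equation}\label{green}
\big\|(\one\otimes\Pi)\big(\mathcal G(z,Y)-m(z)\otimes\one\big)(\one\otimes\Pi)\big\|\to0.
\end{equation}

\subsection{Counting Eigenvalues}\label{counting}

Write \(n_+\) for the number of positive eigenvalues. For Hermitian matrices \(M,B\) of the same size, let
\[\xi(M,B)=n_+(B-BMB)-n_+(B).\]
This is non-increasing in \(M,\) and depends only on the compression of \(M\) to the range of \(B.\) For an invertible Hermitian \(L\) and any \(U\) of compatible size,
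\begin{equation}\label{inertia}
n_+(L-UBU^*)-n_+(L)=\xi(U^*L^{-1}U,B),
\end{equation}
because \(\left(\begin{smallmatrix}L&UB\\BU^*&B\end{smallmatrix}\right)\) is congruent both to \(L\oplus(B-BU^*L^{-1}UB)\) and to \((L-UBU^*)\oplus B.\) For an array \(F\) of size \(r\) and \(z\notin\Sigma_0,\) put \(\xi_F(z)=\xi(m(z)\otimes\one_r,A(F)).\)

\begin{lemma}\label{shift}
Let \(z<z'\) lie in the same gap, and let \(F\) be any array of size \(r.\)

\((i)\) \(\xi_F(z')-\xi_F(z)=\N(P(s^F),[z,z'))\leq Nr.\)

\((ii)\) For \(z\) regular, let \(H_F(z)=m(z)^{-1}\otimes\one_r-A(F).\) Then \(\xi_F(z)=n_+(H_F(z))-r\,n_+(m(z)),\) and \(H_F(z)\) is singular if and only if \(z\) is an eigenvalue of \(P(s^F).\)

\((iii)\) There is \(\delta>0,\) independent of \(r\) and \(F,\) such that \(\xi_F(z)\leq\xi_{F'}(z')\) whenever \(\|F-F'\|\leq\delta.\)
\end{lemma}

\begin{proof}
Let \(B=A(F),\) and write \(m\) for \(m(y)\otimes\one_r,\) with \(y\) in the gap. Let \(U\) embed \(\C^N\otimes\C^r\) in the second block of \(L\) by tensoring with \(\Omega.\) Then
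\[L(y,s^F)=L(y,s)\otimes\one_r-UBU^*,\qquad U^*(L(y,s)^{-1}\otimes\one_r)U=m.\]
Thus \(U^*\) maps the kernel of \(L(y,s^F)\) isomorphically onto that of \(\one-mB.\) The latter has the same dimension as the kernel of \(\one-Bm,\) which lies in the range of \(B.\) Hence the multiplicity of \(y\) as an eigenvalue of \(P(s^F)\) is the nullity of \(B-BmB\) on the range of \(B.\) On this range, \(B-BmB\) is strictly increasing in \(y\) by (\ref{monotone}). This proves \((i).\) Part \((ii)\) follows from the same kernel identity and from (\ref{inertia}) with \(L=m(z)^{-1}\otimes\one_r,\) \(U=\one.\)

For \((iii),\) choose an interval \([y,y']\subset[z,z']\) of regular points, \(y<y'.\) Then \(m(y')^{-1}-m(y)^{-1}\) is positive definite and \(n_+(m(y))=n_+(m(y')).\) For \(\delta\) small, \(H_F(y)\leq H_{F'}(y'),\) whence \(\xi_F(z)\leq\xi_F(y)\leq\xi_{F'}(y')\leq\xi_{F'}(z').\)
\end{proof}

In particular, for \(I,I'\) as in Theorem~\ref{compare}, there is \(\delta>0\) such that
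\begin{equation}\label{stable}
\N(P(s^F),I)\leq\N(P(s^{F'}),I')\qquad\text{for all arrays with }\|F-F'\|\leq\delta.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{compare}]
By Lemma~\ref{bulk}, \(P(Y)\) has no eigenvalue in the closure of \(I'\) with high probability. On this event, the increments in that interval of
\[\mathcal D(z)=\N(P(X),(-\infty,z))-\N(P(Y),(-\infty,z))\]
count the eigenvalues of \(P(X).\) For a tuple \(x\) of matrices, \(n_+(L(z,x))=n_+(K(x))+\N(P(x),(-\infty,z)).\) Since \(K(x)\) is invertible for every \(x,\) \(n_+(K(X))=n_+(K(Y)).\) Now \(K(X)=K(Y)-A(F^\sharp),\) so (\ref{inertia}) gives
\[\mathcal D(z)=\xi(\mathcal G(z,Y),A(F^\sharp)).\]

Fix \(y<z<y'\) in \(I'.\) By (\ref{monotone}) and (\ref{green}), with high probability the compressions to the range of \(\one\otimes\Pi\) satisfy
\[m(y')\otimes\one\leq\mathcal G(z,Y)\leq m(y)\otimes\one.\]
This range contains that of \(A(F^\sharp),\) and so \(\xi_{F^\sharp}(y)\leq\mathcal D(z)\leq\xi_{F^\sharp}(y').\) Apply this with \(y,y'\) moved closer to \(z,\) and then use Lemma~\ref{shift}\((iii)\) and (\ref{split}). There is \(\delta>0\) such that with high probability
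\[\xi_{F'}(y)\leq\mathcal D(z)\leq\xi_{F'}(y')\qquad\text{whenever }\|F'-F\|\leq\delta.\]
Take one triple \(y<z<y'\) in each of the two components of \(I'\setminus I,\) and subtract. By Lemma~\ref{shift}\((i),\) this gives both inequalities.
\end{proof}

\subsection{Cycles of Large Entries}\label{cycles}

Let \(\mathbb K\) be the multigraph on \(\{1,\dots,n\}\) with one edge for each independent off-diagonal entry of \(X.\) At most \(2d\) edges join two given vertices. An array without diagonal entries is a weighting of \(\mathbb K.\) If the edges of non-zero weight form a forest, then conjugation by a diagonal sign matrix makes their weights positive. In that case, \(P(s^F)\) is unitarily equivalent to a direct sum of operators \(P(s^T).\)

The next lemma is needed only for the first claim of Theorem~\ref{main}\((a).\) The encoding of walks in its last step follows the usual one for non-backtracking walks, as in \cite{BBK}.

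\begin{lemma}\label{nocycles}
If \(z\notin\Sigma_\infty\) is regular, then \(\xi_{F^\circ}(z)=0\) with high probability.
\end{lemma}

\begin{proof}
\underline{Step 1.} \emph{Forests.} Let \(T\) be any forest with real weights. By Lemma~\ref{shift}\((ii),\) \(H_T(y)\) is invertible for all \(y\) in a neighborhood of \(z\) that does not depend on \(T.\) Its eigenvalues increase with \(y\) at a rate bounded below, and none of them crosses zero. Therefore, for a constant \(\kappa,\)
\begin{equation}\label{forest}
\|H_T(z)^{-1}\|\leq\kappa\qquad\text{for all forests }T.
\end{equation}
Set
\[C_0=1+\max_c\|A_c\|,\quad\varrho=\frac1{8\kappa C_0},\quad\theta=\frac{e^{-5}}{81},\quad\delta=\frac{\theta\varrho}2,\quad\eta=\frac{2\eta_n}{\delta^2},\quad\ell=\lceil\log n\rceil.\]
Changing weights by at most \(w\) on a graph of maximal degree \(\Delta\) changes \(H\) by at most \(C_0w\Delta\) in norm.

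Let \(x_e\) be the weight of the edge \(e\) in \(F^\circ.\) Call \(e\) \emph{big} if \(|x_e|>\delta,\) and \emph{small} otherwise. By (\ref{variance}), an edge is big with probability at most \(\eta/n.\) The expected number of cycles of big edges is at most \(\sum_{j\geq2}(2d\eta)^j\to0.\) So the event \(\mathcal E\) that the big edges form a forest has high probability. Given the big edges and their weights, the small weights are independent, and (\ref{variance}) yields for large \(n\)
\begin{equation}\label{moments}
|\E[x_e]|\leq\delta\eta/n,\qquad\E|x_e|^j\leq\delta^j\eta/n\quad(j\geq2).
\end{equation}

Let \(H(t)\) be \(H_{F^\circ}(z)\) with all small weights multiplied by \(t.\) On \(\mathcal E,\) scaling the big weights down to zero and using (\ref{forest}) gives \(n_+(H(0))=n\cdot n_+(m(z)).\) By Lemma~\ref{shift}\((ii),\) it suffices to show that with high probability \(H(t)\) is invertible for all \(t\in[0,1].\)

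\underline{Step 2.} \emph{An expansion.} Work on \(\mathcal E,\) and let \(t\) lie in the complex \(n^{-2}\)-neighborhood \(\mathcal U\) of \([0,1].\) A walk is non-backtracking if it never uses the same edge twice in a row. The non-backtracking walks from a vertex \(o\) with fewer than \(\ell\) small steps form a finite tree, rooted at the empty walk. Its edges inherit colors, orientations, and weights from \(\mathbb K.\) Let \(H_o(t)\) be the matrix of this tree, with the small weights again multiplied by \(t.\) It is within \(O(1/n)\) of a matrix covered by (\ref{forest}), and so is invertible.

Let \(\mathcal P(o,v)\) be the set of non-backtracking walks from \(o\) to \(v\) with exactly \(\ell\) small steps, the last step being small. For such a walk \(\pi,\) denote its small steps by \(e_1,\dots,e_\ell,\) and the walk without its last step by \(\pi^-.\) Put
\[\Gamma_\pi=t\,x_{e_\ell}\,H_o(t)^{-1}(\mathrm{root},\pi^-)\,A_\pi,\qquad M(t)_{ov}=\sum_{\pi\in\mathcal P(o,v)}\Gamma_\pi,\]
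where \(A_\pi\) is the matrix \(A_c\) or \(A_c^*\) attached to the last step.

Suppose \(H(t)\phi=0.\) Lift \(\phi\) to the tree by evaluating it at the endpoint of each walk. Applying \(H_o(t)\) to the lift leaves only the terms from the edges that exit the tree, and these are the last steps of the walks \(\pi.\) Solving for the value at the root, for each \(o,\) gives \(\phi=M(t)\phi.\) It is thus enough to prove
\begin{equation}\label{target}
\sup_{t\in\mathcal U}\E\big[\one_{\mathcal E}\|M(t)\|_{HS}^2\big]\leq n^{-8}.
\end{equation}
Indeed, \(\|M(t)\|_{HS}^2\) is subharmonic on \(\mathcal U.\) The mean value inequality on discs of radius \(n^{-2}\) then bounds the expectation of \(\one_{\mathcal E}\sup_{t\in[0,1]}\|M(t)\|^2_{HS}\) by \(O(n^{-6}).\)

\underline{Step 3.} \emph{The weight of a walk.} Let \(S\) be a set of small edges containing \(e_1,\dots,e_\ell,\) and forming a graph of maximal degree at most \(\Delta.\) As a function of \((x_e)_{e\in S},\) the matrix \(\Theta_\pi=\Gamma_\pi/(x_{e_1}\cdots x_{e_\ell})\) extends holomorphically to the set where each \(x_e\) is within \(\delta/\Delta\) of \([-\delta,\delta],\) and there
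\begin{equation}\label{schwarz}
\|\Theta_\pi\|\leq(2/\varrho)^\ell.
\end{equation}

To see this, give the \(\ell-1\) small edges on the tree path from the root to \(\pi^-\) separate complex weights \(\zeta_i,\) with \(|\zeta_i|\leq\varrho.\) Setting \(\zeta=0\) and taking the real parts of all other weights produces a forest. This changes the matrix by at most \(2C_0\varrho+2C_0\delta+O(1/n)\leq1/(2\kappa).\) By (\ref{forest}), the inverse is holomorphic and bounded by \(2\kappa.\) Its \((\mathrm{root},\pi^-)\) block vanishes whenever some \(\zeta_i\) does, as the path is then cut. By the maximum principle, this block divided by \(\prod_i\zeta_i\) is holomorphic and bounded by \(2\kappa\varrho^{1-\ell}.\) Substituting \(\zeta_i=tx_{e_i},\) where \(|t|\leq2\) and \(|tx_{e_i}|\leq4\delta\leq\varrho,\) proves (\ref{schwarz}).

\underline{Step 4.} \emph{The expectation of a pair.} Fix \(\pi,\pi'\in\mathcal P(o,v).\) Suppose their union has \(j\) edges and \(j+1-g\) vertices, and let \(S\) be its set of small edges. Every vertex other than \(o,v\) has degree at least two in the union. As the sum of \(\deg-2\) over the vertices is \(2g-2,\) all degrees are at most \(\Delta:=2g+2.\)

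Write \(\Tr\Gamma_\pi\Gamma_{\pi'}^*=\Psi\prod_{e\in S}x_e^{j_e},\) where \(j_e\geq1\) is the total number of traversals of \(e,\) so that \(\sum_ej_e=2\ell.\) By (\ref{schwarz}) and Cauchy's estimates, a mixed derivative of \(\Psi\) in \(i\) distinct variables is at most \(N(2/\varrho)^{2\ell}(\Delta/\delta)^i\) on \([-\delta,\delta]^S.\) In each variable with \(j_e=1,\) use
\[\E[x\varphi(x)]=\E[x]\varphi(0)+\E\Big[x^2\int_0^1\varphi'(ux)\,du\Big].\]
By (\ref{moments}), such a variable contributes a factor of at most \((1+\Delta)\delta\eta/n,\) and any other contributes at most \(\delta^{j_e}\eta/n.\) Conditionally on the big edges and their weights, this gives
\[|\E[\Tr\Gamma_\pi\Gamma_{\pi'}^*]|\leq N\theta^{2\ell}(2g+3)^{2\ell}(\eta/n)^{|S|}.\]
The probability that the remaining edges of the union are big is at most \((\eta/n)^{j-|S|}.\)

\underline{Step 5.} \emph{The number of pairs.} Choose the union as a spanning tree with \(g\) further edges, then the labels big and small, and then \(o,v.\) There are at most \(4^j\) rooted plane trees of the required size, so the number of choices is at most \((16d)^jn^{j+1-g}(j+1)^{2g+2}.\)

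On \(\mathcal E\) the big edges form a forest, so some spanning tree of the union contains them all. The \(g\) edges outside it are small, whence \(g\leq2\ell.\) Between two steps outside this tree, a non-backtracking walk follows the unique tree path. Each of \(\pi,\pi'\) is thus determined by a sequence of at most \(\ell\) directed edges outside the tree, which leaves at most \((2g+1)^{2\ell}\) pairs.

For large \(n,\) \(16d\eta\leq e^{-2},\) and \(\sum_je^{-2j}(j+1)^{2g+2}\leq5(2g+2)!.\) Consequently,
\[\E\big[\one_{\mathcal E}\|M(t)\|_{HS}^2\big]\leq5Nn\,\theta^{2\ell}\sum_{0\leq g\leq2\ell}(4\ell+2)^{2g+2}n^{-g}(2g+3)^{4\ell}.\]
Finally, for large \(n,\) \((4\ell+2)^2\leq n^{1/2}\) and \(n^{-g/2}(2g+3)^{4\ell}\leq((2g+3)e^{-g/10})^{4\ell}\leq9^{4\ell}.\) The right-hand side is then at most \(n^2(81\theta)^{2\ell}\leq n^{-8},\) which is (\ref{target}).
\end{proof}

\section{Limiting Spectra of \(P(X)\)}\label{limits}

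Subsections~\ref{upper} and \ref{lower} prove the two parts of Theorem~\ref{main}. The remaining three prove Theorem~\ref{poisson}, Corollary~\ref{resolvents}, and Theorem~\ref{example}.

\subsection{The Upper Bound}\label{upper}

It suffices to consider a compact interval \(I.\) If \(I\) is disjoint from \(\Sigma_\infty,\) choose regular points \(z<z'\) with \(I\subset(z,z')\) and \([z,z']\) disjoint from \(\Sigma_\infty.\) By Lemmas~\ref{nocycles} and \ref{shift}\((i),\) \(P(s^{F^\circ})\) has no eigenvalue in \([z,z')\) with high probability. Theorem~\ref{compare} with \(F'=F^\circ\) gives the first claim.

Suppose next \(\PP(|a|>x)=O(x^{-\beta})\) for some \(\beta>2,\) and choose \(\gamma<1/2\) with \(\beta\gamma>1.\) The centering in the definition of \(F\) has norm \(O(n^{1/2-\gamma(\beta-1)})=o(1).\) Fix an integer \(D>1/(\beta\gamma-1).\) A union bound shows that with high probability every row and column of each \(X_c\) has fewer than \(D\) entries with \(\chi=1.\) For fixed \(\delta>0,\) let \(F^\delta\) consist of the off-diagonal entries of \(X\) that exceed \(\delta\) in absolute value. Then with high probability
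\begin{equation}\label{sparse}
\|F-F^\delta\|\leq D\delta+o(1).
\end{equation}
With \(q=\PP(|a|>\delta\sqrt n),\) the expected number of cycles in \(F^\delta\) is at most \(\sum_{j\geq2}(2dnq)^j\to0,\) and the expected number of its subtrees with \(j\) edges is \(O(n^{j+1}q^j).\)

If \(x^{\alpha_{k+1}}\PP(|a|>x)\to0,\) then \(n^{k+2}q^{k+1}\to0.\) With high probability, \(F^\delta\) is then a forest whose components have at most \(k\) edges, and so \(\spec P(s^{F^\delta})\subset\Sigma_k.\) For \(I\) disjoint from \(\Sigma_k,\) choose \(I'\supset I\) with closure disjoint from \(\Sigma_k.\) Theorem~\ref{compare} with \(F'=F^\delta,\) \(\delta\) small, completes the proof of part \((a).\)

\subsection{The Lower Bound}\label{lower}

By (\ref{split}), \(P(X)-P(Y)\) has rank \(o(n).\) Lemma~\ref{bulk} then shows that the empirical spectral distribution of \(P(X)\) converges to the spectral distribution of \(P(s).\) The support of the latter is \(\Sigma_0,\) which proves the first claim of \((b).\)

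Let now \(a\) have index \(\alpha\in[2,\alpha_k),\) and let \(O\) be an open set meeting \(\Sigma_k\) but not \(\Sigma_0.\) It contains an eigenvalue of \(P(s^T)\) for a tree \(T\) with \(j\) edges, \(1\leq j\leq k.\) Fix \(\epsilon>0\) smaller than its weights. A \emph{copy} of \(T\) is an embedding in \(\mathbb K,\) respecting colors and orientations, under which the absolute values of the entries of \(X\) are within \(\epsilon\) of the weights.

Put \(\rho=n\PP(|a|>\sqrt n),\) so that \(\rho\to0.\) By regular variation, the number \(Z\) of copies has mean of order
\[n\rho^j=n^{1-j(\alpha-2)/2+o(1)}\to\infty.\]
Pairs of copies sharing a forest with \(i\geq1\) edges and \(i'\geq1\) components contribute \(O(n^{-i'}\rho^{-i})=O(1/(n\rho^j))\) to \(\operatorname{Var}(Z)/\E[Z]^2.\) Hence \(Z/\E[Z]\to1\) in probability.

Call a copy \emph{isolated} if the other entries of \(F\) in its rows and columns have sum of squares at most \(\epsilon^2.\) These entries are independent of those of the copy. By (\ref{variance}), the expected number of non-isolated copies is \(O(\eta_n)\E[Z].\) So an isolated copy exists with high probability.

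Obtain \(F'\) from \(F\) by setting those other entries to zero, and replacing the entries of the copy by the weights of \(T,\) keeping their signs. Then \(\|F'-F\|\leq C\epsilon+o(1),\) with \(C\) depending only on \(j\) and \(d,\) and \(P(s^T)\) is unitarily equivalent to a direct summand of \(P(s^{F'}).\) For \(\epsilon\) small, Theorem~\ref{compare} gives an eigenvalue of \(P(X)\) in \(O.\) This completes the proof of Theorem~\ref{main}.

\subsection{The Outliers}\label{outliers}

Assume the hypotheses of Theorem~\ref{poisson}. Then (\ref{sparse}) holds, and \(\Lambda_n=n\rho^k.\) Let \(O\) be a finite union of open intervals, with compact closure disjoint from \(\Sigma_{k-1}.\) By Lemma~\ref{shift}\((i)\) and (\ref{stable}), the map \(T\mapsto\Xi^T\) is vaguely continuous in the weights, and \(\Xi^T(O)=O(|T|+1).\)

Deleting an edge from a tree with \(k\) edges leaves two trees whose spectra lie in \(\Sigma_{k-1}.\) So by (\ref{stable}) there is \(\delta_1>0\) such that \(\Xi^T(O)=0\) whenever \(|T|=k\) and some weight is at most \(\delta_1.\) In particular, the limits in the theorem are locally finite.

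Fix \(\delta<\delta_1,\) and let \(\Xi^\delta_n\) be the counting measure of the eigenvalues of \(P(s^{F^\delta})\) in \(O.\) With high probability, \(F^\delta\) is a forest, and \(\Xi_n^\delta\) is the sum of \(\Xi^T\) over its components. Components with fewer than \(k\) edges contribute nothing. In a component with more than \(k\) edges, every edge and every subtree with \(k\) edges lies in a subtree with \(k+1\) edges. The expected number of the latter is \(O(n\rho^{k+1})=o(\Lambda_n).\) Hence, up to a mass that is \(o(\Lambda_n)\) in probability, \(\Xi_n^\delta\) is the sum of \(\Xi^T\) over all the subtrees of \(F^\delta\) with \(k\) edges.

Label the vertices of these subtrees by \(0,\dots,k\) in increasing order. By regular variation, their intensity divided by \(\Lambda_n\) converges weakly to the restriction of \(\nu_k\) to weights above \(\delta.\) In case \((a),\) a family of distinct subtrees that are not vertex-disjoint has a connected part with more than \(k\) edges, and such families contribute \(o(1)\) to the factorial moments. The subtrees thus converge to a Poisson process. In case \((b),\) the variance bound of subsection~\ref{lower} gives a law of large numbers. In both cases, \(\Xi_n^\delta\) has the limit stated in the theorem, on \(O,\) for every \(\delta<\delta_1.\)

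Lastly, let \(I\) be a compact interval in \(O\) whose endpoints are almost surely not charged by the limit. Let \(I_-\) be a compact interval in its interior, and \(I_+\supset I\) an open interval in \(O.\) For \(\delta\) small, Theorem~\ref{compare} and (\ref{sparse}) give with high probability
\[\Xi_n^\delta(I_-)\leq\Xi_n(I)\leq\Xi_n^\delta(I_+).\]
Letting the endpoints of \(I_\pm\) tend to those of \(I\) proves the joint convergence of the counts for finitely many such intervals, and with it Theorem~\ref{poisson}.

When \(x^4\PP(|a|>x)\to c\in(0,\infty),\) the largest entry of \(X\) is tight, and by (\ref{sparse}) so is \(\|X\|.\) No eigenvalue then escapes to infinity, and Theorems~\ref{main}\((b)\) and \ref{poisson}\((a)\) yield
\[\lambda_{\max}(P(X))\Rightarrow\sup\Big(\Sigma_0\cup\bigcup_{T\in\mathcal T}\spec P(s^T)\Big),\]
where \(\mathcal T\) is the Poisson process of single edges. Taking \(P=Q^*Q\) gives the limiting law of \(\|Q(X)\|\) for every polynomial \(Q.\)

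\subsection{The Resolvents}

To prove Corollary~\ref{resolvents}, replace \(Q\) by \(Q^*Q,\) so that it is self-adjoint. Its linearization from subsection~\ref{linear} has the form
\[L_0(z)-\sum_c\big(B_c\otimes R_c+B_c^*\otimes R_c^*\big)=L_0(z)-\sum_cU_c^*D_c^{-1}U_c,\]
\[U_c=\begin{pmatrix}B_c^*\\ \one\end{pmatrix},\qquad D_c=\begin{pmatrix}0&-i-x_c\\ i-x_c&0\end{pmatrix}.\]
This is the Schur complement of \(\bigoplus_cD_c\) in a self-adjoint polynomial \(\mathcal L_z(x)\) of degree one. Since \(\|R_c\|,\|D_c^{-1}\|\leq1,\) (\ref{inverse}) gives
\[\|(z-Q(R(x)))^{-1}\|\leq\|\mathcal L_z(x)^{-1}\|\leq C_z\big(1+\|(z-Q(R(x)))^{-1}\|\big)\]
for all self-adjoint tuples \(x,\) with no restriction on their norms.

It follows that \(z\) belongs to the closure \(\mathcal S\) of \(\bigcup_{|T|\leq k}\spec Q(R(s^T))\) if and only if \(0\) belongs to the set \(\Sigma_k\) of the polynomial \(\mathcal L_z.\) Apply Theorem~\ref{main} to \(\mathcal L_z.\) If \(z\in\mathcal S,\) then \(\dist(z,\spec Q(R(X)))\to0\) in probability. If \(z\notin\mathcal S,\) this distance is bounded below with high probability. All these spectra lie in a fixed interval, so compactness gives \(d_H(\spec Q(R(X)),\mathcal S)\to0\) in probability. The corollary follows.

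\subsection{The Smallest Eigenvalue}

Since \(P_\lambda\geq0,\) Theorem~\ref{main} reduces Theorem~\ref{example} to computing \(z_k:=\min\Sigma_k.\) Let \(z<z_0,\) and consider
\[\mathcal L(z,x)=\begin{pmatrix}-z&x_1-\lambda&x_2-\lambda\\x_1-\lambda&-1&0\\x_2-\lambda&0&-1\end{pmatrix}=a_0\otimes\one+a_1\otimes x_1+a_2\otimes x_2,\]
whose Schur complement is \(P_\lambda(x)-z.\) The matrix \(G=(\mathrm{id}\otimes\tau)\mathcal L(z,s)^{-1}\) satisfies the semicircular equation \(G^{-1}=a_0-a_1Ga_1-a_2Ga_2\) (see \cite{HT}; the real case follows by letting an imaginary part tend to zero). Put
\[g=G_{00}=\tau((P_\lambda(s)-z)^{-1})>0,\qquad\mu=\lambda+G_{10},\qquad h=G_{11}.\]
These are real, and by symmetry between the two variables,
\[G^{-1}=\begin{pmatrix}-z-2h&-\mu&-\mu\\-\mu&-1-g&0\\-\mu&0&-1-g\end{pmatrix}.\]
Inverting gives
\[G_{10}=-\frac{\mu g}{1+g},\qquad h=-\frac1{1+g}+\frac{\mu^2g}{(1+g)^2},\qquad\frac1g=-z-2h+\frac{2\mu^2}{1+g},\]
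from which
\[\mu=\frac{\lambda(1+g)}{1+2g},\qquad z=Z(g):=\frac{2\lambda^2}{(1+2g)^2}+\frac2{1+g}-\frac1g.\]
Let \(T=(F_1,F_2)\) be a weighted tree. As in Lemma~\ref{shift}, \(z\) is an eigenvalue of \(P_\lambda(s^T)\) if and only if \(G^{-1}\otimes\one+a_1\otimes F_1+a_2\otimes F_2\) is singular. By a Schur complement, this means
\begin{equation}\label{eigen}
2\mu^2-\frac{1+g}g\in\spec\big((F_1-\mu)^2+(F_2-\mu)^2\big).
\end{equation}
If \(\lambda^2\leq2,\) then \(2\lambda^2g(1+g)<(1+2g)^2,\) and the left-hand side is negative. Hence \(\min\Sigma_\infty=z_0,\) which proves part \((a).\)

Take \(\lambda=4.\) On \((0,1/12],\) \(Z'(g)\geq144-128-2>0.\) The function \(g(z)\) increases from \(0,\) and it must exceed \(1/12\) before \(z_0.\) Otherwise, \(Z^{-1}\) would continue it analytically across \(z_0\) with real values, which is impossible at a point of the support of the spectral distribution. So \(g\) maps \((-\infty,Z(1/12)]\) increasingly onto \((0,1/12],\) and \(Z(1/12)<z_0.\) After dividing the weights by \(\mu,\) (\ref{eigen}) becomes
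\[\frac74-\frac1{16g(1+g)}\in\spec\big((F_1-1)^2+(F_2-1)^2\big).\]
Let \(b_k\) be the infimum of the spectra on the right over trees with at most \(k\) edges. It is shown below that \(1=b_1>b_2>\cdots\) and \(b_k\to0.\) Given this, for \(1\leq k\leq\infty\) and \(b_\infty=0,\)
\[z_k=Z(g_k),\qquad\text{where }g_k>0\text{ solves }g_k(1+g_k)=\frac1{28-16b_k}\leq\frac1{12}.\]
These numbers are strictly decreasing and smaller than \(z_0.\) Substituting \(b_1=1\) and \(b_\infty=0\) gives \(6+4\sqrt3\) and \(4\sqrt{14}-14,\) as claimed in \((b).\)

It remains to study \(b_k.\) Fix a colored tree, and let \(\sigma_u=\pm1\) alternate along its edges. A \emph{block} is a component of the subgraph of one color, isolated vertices included. Each vertex thus lies in exactly two blocks. On a block \(B\) of color \(c,\) and for any real vector \(v,\) \(F_cv\) is orthogonal to \((\sigma_uv_u)_{u\in B}.\) If no \(v_u\) vanishes, then \(F_cv\) fills this orthogonal complement as the weights range over \(\R,\) because the \(|B|-1\) edges contribute linearly independent vectors. Allowing real weights does not change \(b_k.\) Taking \(q_u=v_u^2\) and using continuity, \(b_k\) is therefore the minimum of
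\[\mathcal Q(q)=\sum_{\text{blocks }B}\frac{\big(\sum_{u\in B}\sigma_uq_u\big)^2}{\sum_{u\in B}q_u}\qquad(0/0:=0)\]
over colored trees with at most \(k\) edges and probability vectors \(q\) on their vertices. This gives \(b_1=1.\) The uniform vector on a path with alternating colors gives \(b_k\leq2/(k+1).\)

Consider a minimizer for \(k.\) Form a graph whose nodes are the blocks, with one edge for each vertex \(u,\) joining the two blocks that contain \(u.\) This graph is connected and has one more node than it has edges, so it is a tree. The edges with \(q_u>0\) form a non-empty forest in it, which has a leaf. Hence some block \(B\) contains exactly one vertex \(u\) with \(q_u>0.\)

Attach to \(u\) a new vertex of mass \(\epsilon,\) by an edge of the color of \(B.\) The term of \(B\) changes from \(q_u\) to
\[\frac{(q_u-\epsilon)^2}{q_u+\epsilon}=q_u-3\epsilon+O(\epsilon^2),\]
and the new block of the other color contributes \(\epsilon.\) After normalizing the masses,
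\[b_{k+1}\leq\frac{b_k-2\epsilon+O(\epsilon^2)}{1+\epsilon}<b_k\]
for small \(\epsilon.\) This finishes the proof of Theorem~\ref{example}.

\end{document}
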